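# Complemented subspaces of ℓ₂-sums of Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that if $X$ is K-convex and not isomorphic to a Hilbert space, then $\ell_2(X)$ has a continuum of mutually non-isomorphic complemented subspaces without unconditional bases. We also classify the complemented subspaces of $\ell_2(\ell_1)$, of $\ell_2(c_0)$, and of the other two-fold sums built from $c_0$, $\ell_1$ and $\ell_2$. All of these have unconditional bases. Thus $\ell_2(\ell_q)$ has only finitely many complemented subspaces, up to isomorphism, exactly when $\ell_q$ has a unique unconditional basis.

## 1. Introduction

A subspace of a Banach space is *complemented* if it is the range of a bounded projection. There are few spaces whose complemented subspaces are known up to isomorphism. Pełczyński [17] determined them for $\ell_p$ and $c_0$, Edelstein and Wojtaszczyk [7] for finite direct sums of these spaces, and Odell [16] for $\ell_p(\ell_2)$ with $1<p<\infty$. Bourgain, Casazza, Lindenstrauss and Tzafriri [4] did the same for the $c_0$-sums of $\ell_1^n$ and of $\ell_2^n$, and for their duals. In each case the list is finite and every space on it has an unconditional basis. As far as we know, nothing beyond the obvious finite list has been found in any of the spaces $\ell_p(\ell_q)$.

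This subject is closely tied to the uniqueness of unconditional bases. Among spaces with a symmetric basis, uniqueness holds only for $c_0,\ell_1,\ell_2$ [14]. By [4] it holds, up to permutation, for $\ell_1(\ell_2)$, $c_0(\ell_2)$, $\ell_1(c_0)$ and $c_0(\ell_1)$, and it fails for $\ell_2(\ell_1)$ and $\ell_2(c_0)$. Casazza and Kalton [5] obtained many more examples by describing the complemented subspaces of a lattice which are *assumed* to have an unconditional basis; see [1], [2] for later developments. Whether this assumption is automatic in a space with an unconditional basis is an old question ([12], Section 1.d). It is automatic for norm-one projections on complex spaces with a 1-unconditional basis [8], while the analogous statement for non-separable lattices is false [6].

Our main result (Theorem 5.2) is that the assumption fails in $\ell_2(X)$ for *every* K-convex space $X$ which is not Hilbertian. In fact $\ell_2(X)$ then has a continuum of mutually non-isomorphic complemented subspaces without unconditional bases. The point is not the existence of a single example. It is that the phenomenon characterizes Hilbert space among K-convex spaces, and that it occurs in spaces as simple as $\ell_2(\ell_q)$, where it rules out a finite classification.

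The closest earlier results concern uncomplemented subspaces. Komorowski and Tomczak-Jaegermann [9] proved that $X$ is Hilbertian if every subspace of $\ell_2(X)$ has an unconditional basis. Mankiewicz and Tomczak-Jaegermann [15] proved the same if every quotient of every subspace of $\ell_2(X)$ has a basis. The obstruction in [9] is the failure of local unconditional structure. That property passes to complemented subspaces, so it is of no use here.

In Section 3 we adapt the truncation and random partition method of [5] to show that a non-Hilbertian complemented subspace of $\ell_2(\ell_{4/3})$ with an unconditional basis has rapidly growing type 2 constants. In Section 4 we build spaces whose type 2 constants are unbounded but grow as slowly as we please. In Section 5 we show that they are complemented both in $\ell_2(\ell_{4/3})$ and in $\ell_2(X)$, passing to duals if $X$ has type 2. Two classical devices enter: Rosenthal's complemented spans of independent random variables [19], and the representation of a Besov space as a retract of a weighted sequence space ([3], Section 6.4).

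In Section 6 we show that K-convexity cannot be dropped. Each of $\ell_2(\ell_1)$ and $\ell_2(c_0)$ has only six infinite-dimensional complemented subspaces, all with unconditional bases. The same list serves for the other four sums mentioned above (Theorem 6.4).

## 2. Definitions and notation

All spaces are real. In the notation $\ell_p(\ell_q)$ and $(\sum E_n)_p$, the index $\infty$ refers to $c_0$. A *sequence space* is a space whose unit vectors form a normalized 1-unconditional basis. The letters $C$ and $c$ denote positive constants which may change from line to line.

An operator *$C$-factors* through $Z$ if it can be written as $VU$, with $U$ into $Z$ and $\|U\|\|V\|\le C$. The identity of $Y$ factors through $Z$ if and only if $Y$ is isomorphic to a complemented subspace of $Z$.

We write $(r_i)$ for independent random signs and $(\gamma_i)$ for independent standard Gaussian variables. Let $t_k(X)$ be the least constant such that
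$$\Big(\mathbb E\Big\|\sum_{i=1}^k r_ix_i\Big\|^2\Big)^{1/2}\le t_k(X)\Big(\sum_{i=1}^k\|x_i\|^2\Big)^{1/2}\qquad(x_i\in X).$$
Then $t_1=1$ and $t_k\le t_{k+1}\le t_k+1$, and $X$ has type 2 if and only if $(t_k)$ is bounded. Also $t_k((\sum E_n)_2)=\sup_n t_k(E_n)$. Put $\ell(x_1,\dots,x_k)=(\mathbb E\|\sum\gamma_ix_i\|^2)^{1/2}$.

We will use the following known facts.

**(A)** (Krivine; [13], Theorem 1.f.14.) If $T$ is an operator between Banach lattices, then
$$\Big\|\Big(\sum|Tx_i|^2\Big)^{1/2}\Big\|\le K_G\|T\|\,\Big\|\Big(\sum|x_i|^2\Big)^{1/2}\Big\|.$$

**(B)** (Pisier [18]; see also [21].) A space $X$ is *K-convex* if and only if it does not contain $\ell_1^n$'s uniformly. In that case $X^*$ is K-convex, and Gaussian and Rademacher averages are equivalent in both spaces. Moreover, there is $K$ such that for any $x_1,\dots,x_k\in X$ there are $x_i^*\in X^*$ with
$$\sum\langle x_i,x_i^*\rangle=\ell(x_1,\dots,x_k),\qquad \ell(x_1^*,\dots,x_k^*)\le K.$$

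**(C)** (Tomczak-Jaegermann [20].) Up to an absolute factor, the Gaussian cotype 2 constant of a space of dimension at most $k$ can be computed with $k$ vectors.

**(D)** (Kwapień [10].) A space of type 2 and cotype 2 is isomorphic to a Hilbert space.

Finally, $\ell_2(\ell_q)$ is 2-concave, and so has cotype 2, when $1\le q\le2$.

## 3. Complemented unconditional basic sequences

In this section $Z=\ell_2(\ell_{4/3})$, regarded as a space of functions of $(s,t)\in\mathbb N^2$ with $\|f\|^2=\sum_s\|f(s,\cdot)\|_{4/3}^2$. Thus $Z^*=\ell_2(\ell_4)$.

Let $U$ be a sequence space, and let $A:U\to Z$ and $B:Z\to U$ be operators with $BA=I$. Constants may depend on $\|A\|$ and $\|B\|$. Put
$$f_i=Ae_i,\qquad g_i=B^*e_i^*,\qquad h_i=|f_ig_i|.$$
We regard $h_i$ as a finite measure on $\mathbb N^2$. Its total mass is at least one.

**Lemma 3.1.** *Let $\eta$ be finitely supported, and suppose that $h_i(D_i)\ge\frac14$ for $i\in\operatorname{supp}\eta$. Then*
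$$\|\eta\|_U\le C\Big\|\Big(\sum\eta_i^2f_i^21_{D_i}\Big)^{1/2}\Big\|_Z,\qquad \|\eta\|_{U^*}\le C\Big\|\Big(\sum\eta_i^2g_i^21_{D_i}\Big)^{1/2}\Big\|_{Z^*}.$$

*Proof.* For finitely supported $\zeta$, the Cauchy–Schwarz inequality gives
$$\sum|\eta_i\zeta_i|\le4\sum|\eta_i\zeta_i|h_i(D_i)\le4\Big\langle\Big(\sum\eta_i^2f_i^21_{D_i}\Big)^{1/2},\Big(\sum\zeta_i^2g_i^2\Big)^{1/2}\Big\rangle.$$
By (A), the last function has norm at most $C\|\zeta\|_{U^*}$. The other inequality is proved in the same way. ∎

**Theorem 3.2.** *Let $Y$ be a complemented subspace of $\ell_2(\ell_{4/3})$ with an unconditional basis. If $\liminf_k k^{-1/4}t_k(Y)=0$, then $Y$ is isomorphic to a Hilbert space.*

*Proof.* Let $U$ be the sequence space given by the normalized basis. Cotype 2 gives $\|\xi\|_2\le C\|\xi\|_U$. It therefore suffices to bound $\|\xi\|_2$ from below when $\xi\ge0$ is finitely supported and $\|\xi\|_U=1$.

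Choose $\xi^*\ge0$ with $\|\xi^*\|_{U^*}=1$ and $\sum\xi_i\xi_i^*=1$. From now on $i$ ranges over the indices with $\xi_i\xi_i^*>0$. By (A), the functions
$$F=\Big(\sum\xi_i^2f_i^2\Big)^{1/2},\qquad G=\Big(\sum\xi_i^{*2}g_i^2\Big)^{1/2}$$
have norms at most $C$ in $Z$ and $Z^*$ respectively.

Let $u_i=(\xi_i^*g_i/G)^2$ on the support of $h_i$, and $u_i=0$ elsewhere, so that $\sum u_i\le1$. Let $\delta_i\in(0,1]$ be a median of $u_i$ with respect to $h_i$. Both of the sets
$$D_i=\{0<u_i\le\delta_i\},\qquad D_i'=\{u_i\ge\delta_i\}$$
then have $h_i$-measure at least $\frac12$.

Take independent $\{0,1\}$-valued variables $\chi_i$ with means $\delta_i$, and put
$$\eta_i=\chi_i\delta_i^{-1/2}\xi_i,\qquad\eta_i^*=\chi_i\delta_i^{-1/2}\xi_i^*.$$
At each point $(s,t)$, the variable $\Sigma=\sum\eta_i^{*2}g_i^21_{D_i}$ has mean at most $G^2$. Its variance is at most $G^4\sum\delta_i^{-1}u_i^21_{D_i}\le G^4$. By Lemma 3.1 and Jensen's inequality,
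$$\mathbb E\|\eta^*\|_{U^*}^2\le C\,\mathbb E\sum_s\Big(\sum_t\Sigma(s,t)^2\Big)^{1/2}\le C\|G\|^2\le C.$$
Since $\mathbb E\langle\eta,\eta^*\rangle=1$, we obtain
$$1\le C\,\mathbb E\|\eta\|_U^2.\tag{3.1}$$

We now estimate $\eta$ from above. Put
$$b_i(s)=\delta_i^{-1/2}\|(\xi_if_i1_{D_i'})(s,\cdot)\|_{4/3},\qquad\Phi(s)=\|F(s,\cdot)\|_{4/3}.$$
As $\sum\delta_i1_{D_i'}\le1$, Hölder's inequality gives $\sum\delta_i^{1/3}|\xi_if_i|^{4/3}1_{D_i'}\le F^{4/3}$. Summing over $t$ gives the first of the following two estimates, and the second follows from $\|f_i\|\le C$:
$$\sum_i\delta_ib_i(s)^{4/3}\le\Phi(s)^{4/3},\qquad\sum_s\sum_i\delta_ib_i(s)^2\le C\|\xi\|_2^2.\tag{3.2}$$
Suppose that $h_i(D_i'\cap(O_i\times\mathbb N))\ge\frac14$ for all $i$ in a set $J$. Lemma 3.1 and the inequality $\|\cdot\|_2\le\|\cdot\|_{4/3}$ then give
$$\|1_J\eta\|_U^2\le C\sum_s\Big(\sum_{i\in J}\chi_ib_i(s)^{4/3}1_{O_i}(s)\Big)^{3/2}.\tag{3.3}$$

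Fix $k$ and let $O_i=\{s:b_i(s)^{4/3}>\Phi(s)^{4/3}/k\}$. Let $J_1$ be the set of those $i$ with $h_i(D_i'\cap(O_i\times\mathbb N))\ge\frac14$, and let $J_2$ be the set of the remaining indices.

By (3.2), $\sum_i\delta_i1_{O_i}(s)\le k$. Hölder's and Jensen's inequalities therefore give, for each $s$,
$$\mathbb E\Big(\sum_i\chi_ib_i^{4/3}1_{O_i}\Big)^{3/2}\le\mathbb E\Big[\Big(\sum_i\chi_ib_i^2\Big)\Big(\sum_j\chi_j1_{O_j}\Big)^{1/2}\Big]\le(1+k)^{1/2}\sum_i\delta_ib_i^2.$$
Hence $\mathbb E\|1_{J_1}\eta\|^2\le Ck^{1/2}\|\xi\|_2^2$.

On $J_2$ we may use (3.3) with the complements $O_i^c$. Partition $J_2$ into $k$ classes, assigning the indices uniformly, independently of one another and of $(\chi_i)$. For a fixed class $J$, the variable
$$\sum_{i\in J}\chi_ib_i(s)^{4/3}1_{O_i^c}(s)$$
has mean at most $\Phi(s)^{4/3}/k$, by (3.2). Its variance is at most the square of this bound. Its moment of order $3/2$ is thus at most $2\Phi(s)^2k^{-3/2}$, and so $\mathbb E\|1_J\eta\|^2\le Ck^{-3/2}$. Adding the $k$ classes and using unconditionality, we get
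$$\mathbb E\|1_{J_2}\eta\|^2\le C\,t_k(U)^2k^{-1/2}.$$

Now (3.1) yields
$$1\le Ck^{1/4}\|\xi\|_2+Ck^{-1/4}t_k(U).$$
Choose $k$, independently of $\xi$, so that the last term is at most $\frac12$. This gives the required lower bound. ∎

## 4. A family of finite-dimensional spaces

For $m,\beta\ge1$ and $x\in\mathbb R^N$ define
$$|x|_{m,\beta}=\|x\|_2+\inf\{\beta\|x'\|_2+m^{-1/4}\|x''\|_{4/3}:x=x'+x''\}.$$
This norm is close to $\|x\|_2$ on vectors with at most $m$ nonzero coordinates, and close to $\beta\|x\|_2$ on very flat vectors.

We shall let $m$ increase with a "time" variable, and allow $\beta$ to be large only for functions which vary slowly in time. For a small family of slowly varying functions, the transition between the two regimes occupies too few times to affect the type constants.

**Lemma 4.1.**

1. *We have $\|x\|_2\le|x|_{m,\beta}\le2\beta\|x\|_2$. The norm decreases with $m$, and $|x|_{m,\beta'}\le\max(1,\beta'/\beta)|x|_{m,\beta}$.*
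2. *We have $|e_i|_{m,\beta}\le2$. If $N\ge m\beta^4$ and $x\in\{-1,1\}^N$, then $|x|_{m,\beta}\ge\beta\sqrt N$.*
3. *If $m'\ge km$, then $\mathbb E|\sum_{i=1}^kr_ix_i|_{m',\beta}^2\le C\sum_{i=1}^k|x_i|_{m,\beta}^2$, with $C$ absolute.*

*Proof.* Part (1) and the first assertion of (2) are immediate. If $x=x'+x''$ is a vector of signs, then $N\le N^{1/2}\|x'\|_2+N^{1/4}\|x''\|_{4/3}$, which gives the second assertion.

For (3), decompose each $x_i$ optimally. The Euclidean terms are handled by orthogonality. Since $\ell_{4/3}$ has type $4/3$,
$$\mathbb E\Big\|\sum r_ix_i''\Big\|_{4/3}^2\le Ck^{1/2}\sum\|x_i''\|_{4/3}^2.\qquad∎$$

Fix integers $n\ge1$ and $\rho\ge2$, and reciprocals of integers $\varepsilon_j$ satisfying
$$\varepsilon_0=1,\qquad\varepsilon_{j+1}\le2^{-10}\varepsilon_j.\tag{4.1}$$
Put
$$L=2/\varepsilon_n,\qquad m_l=\rho^l,\qquad N=16^n\rho^L.$$
All constants in the rest of this section are absolute.

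Let $V$ be the space of functions $f:\{1,\dots,L\}\to\mathbb R^N$. For $0\le\kappa\le n$, let $W_\kappa$ be $V$ with the norm
$$\|f\|_\kappa=\Big(\sum_{l=1}^L|f(l)|_{m_l,2^\kappa}^2\Big)^{1/2},$$
and let $W=(\sum_{\kappa=0}^nW_\kappa)_2$. Denote by $\Pi_j$ the projection of $W$ onto the summands with $\kappa\ge j$.

Define the shift $S$ on $V$ by $(Sf)(l)=f(l-1)$, with $(Sf)(1)=0$. By Lemma 4.1(1), it is a contraction on every $W_\kappa$. We also let it act on $W$, summand by summand. The averages
$$R_\kappa=\varepsilon_\kappa\sum_{i\ge0}(1-\varepsilon_\kappa)^iS^i\quad(0\le\kappa\le n),\qquad R_{n+1}=0,$$
commute and are contractions on each $W_\nu$. Note that $R_0=I$. For $0\le\kappa\le n$ put
$$\Delta_\kappa=R_\kappa-R_{\kappa+1},\qquad\Gamma_\kappa=3(R_\kappa+R_{\kappa+1})-2(R_\kappa^2+R_\kappa R_{\kappa+1}+R_{\kappa+1}^2).$$
With $\phi(z)=3z^2-2z^3$ we have $\Gamma_\kappa\Delta_\kappa=\phi(R_\kappa)-\phi(R_{\kappa+1})$. Hence $\sum_\kappa\Gamma_\kappa\Delta_\kappa=I$.

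It follows that the operator $P$ on $W$ with matrix $(\Delta_\kappa\Gamma_\nu)_{\kappa,\nu}$ is a projection onto
$$E=\{(\Delta_\kappa f)_{\kappa=0}^n:f\in V\}.$$

**Lemma 4.2.** *We have $\|P\|\le C$, and $\|(I-S)\Pi_jP\|\le C\varepsilon_j^{1/2}$ for every $j$.*

*Proof.* We first estimate norms on any one fixed summand. For $\kappa\le n$, the identity $(I-(1-\varepsilon_\kappa)S)R_\kappa=\varepsilon_\kappa I$ gives
$$(I-S)R_\kappa=\varepsilon_\kappa(I-SR_\kappa),\qquad I-R_\kappa=\frac{1-\varepsilon_\kappa}{\varepsilon_\kappa}(I-S)R_\kappa.$$
Thus $\|(I-S)R_\kappa\|\le2\varepsilon_\kappa$, and
$$\|R_a(I-R_b)\|\le2\cdot2^{-10(a-b)}\qquad(b\le a\le n+1).\tag{4.2}$$

For commuting $u,v$ we have
$$u-v=u(1-v)-v(1-u)$$
and
$$3(u+v)-2(u^2+uv+v^2)=u(1-v)+v(1-u)+2u(1-u)+2v(1-v).$$
So $\Delta_\kappa$ and $\Gamma_\kappa$ are linear combinations, with bounded coefficients, of the operators $R_a(I-R_b)$ with $a,b\in\{\kappa,\kappa+1\}$.

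In each term of $\Delta_\kappa\Gamma_\nu$, pair the factor $R_a$ belonging to the larger of $\kappa,\nu$ with the factor $I-R_b$ belonging to the smaller. By (4.2),
$$\|\Delta_\kappa\Gamma_\nu\|\le C2^{-10|\kappa-\nu|}.$$
Also $\|(I-S)\Delta_\kappa\Gamma_\nu\|\le C\varepsilon_\kappa$. Taking a geometric mean,
$$\|(I-S)\Delta_\kappa\Gamma_\nu\|\le C\varepsilon_\kappa^{1/2}2^{-5|\kappa-\nu|}.$$

The identity from $W_\nu$ to $W_\kappa$ has norm at most $2^{|\kappa-\nu|}$. Both assertions now follow from Young's inequality for convolutions. ∎

**Proposition 4.3.**

1. *If $k\le\varepsilon_j^{-1/2}$, then $t_k(E)\le C2^j$.*
2. *$t_N(E)\ge2^n/8$.*

*Proof.* (1) Let $y_1,\dots,y_k\in E$ satisfy $\sum\|y_i\|^2=1$. Put $w=\sum r_iy_i$ and $d=\lceil\log_2k\rceil$, and write
$$w=(I-\Pi_j)w+S^d\Pi_jw+(I-S^d)\Pi_jw.$$
The first term lies in a space which is $2^j$-isomorphic to a Hilbert space, so its root mean square norm is at most $2^j$. Since $m_{l+d}\ge km_l$, Lemma 4.1(3) bounds the root mean square norm of the second term by $C$. By Lemma 4.2, the norm of the third is at most
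$$Cd\,\varepsilon_j^{1/2}\|w\|\le Ck\varepsilon_j^{1/2}\le C.$$

(2) For $i\le N$ let $f_i\in V$ be constantly equal to $e_i$, and let $y_i=(\Delta_\kappa f_i)_\kappa$. For $\kappa\le n$,
$$(R_\kappa f_i)(l)=(1-(1-\varepsilon_\kappa)^l)e_i.$$
For $\kappa<n$ this gives
$$\|\Delta_\kappa f_i\|_\kappa^2\le4\sum_l(1-\varepsilon_{\kappa+1})^{2l}\le4/\varepsilon_{\kappa+1},$$
while $\|\Delta_nf_i\|_n^2\le4L$. Therefore $\|y_i\|^2\le8L$.

On the other hand, $\Delta_n=R_n$, and $1-(1-\varepsilon_n)^l\ge\frac12$ for $l\ge L/2$. By Lemma 4.1(2), for every choice of signs,
$$\Big\|\sum_{i=1}^N\pm y_i\Big\|^2\ge\frac L2\cdot\frac14\cdot4^nN.$$
The assertion follows. ∎

## 5. ℓ₂-sums of K-convex spaces

The norms of Section 4 need not occur in $\ell_2(X)$. The next lemma shows that the identity between two of them factors through $\ell_2(X)$, provided that $m$ is increased sufficiently.

**Lemma 5.1.** *Let $X$ be K-convex and not of type 2. There is $C=C(X)$ with the following property. For every $\beta\ge1$ there is an integer $\rho(X,\beta)$ such that, for all positive integers $N,m$ and all $m'\ge\rho(X,\beta)m$, the identity*
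$$(\mathbb R^N,|\cdot|_{m,\beta})\longrightarrow(\mathbb R^N,|\cdot|_{m',\beta})$$
*$C$-factors through a finite $\ell_2$-sum of copies of $X$.*

*Proof.* Constants depend only on $X$. Let $k$ be the least integer with $t_k(X)\ge\beta$, so that $t_k(X)\le2\beta$. By (B), there are $x_1,\dots,x_k\in X$ and $x_1^*,\dots,x_k^*\in X^*$ with
$$\sum\|x_i\|^2=1,\qquad\sum\langle x_i,x_i^*\rangle=1,\qquad\ell(x_1^*,\dots,x_k^*)\le C/\beta.\tag{5.1}$$
By duality, the cotype 2 constant of $X^*$ computed with $k$ vectors is at most $t_k(X)$. Hence (B) and (C) give
$$\sum_\mu\|z_\mu^*\|^2\le C\beta^2\,\mathbb E\Big\|\sum_\mu r_\mu z_\mu^*\Big\|^2\tag{5.2}$$
for every finite family $(z_\mu^*)$ in the span of $x_1^*,\dots,x_k^*$.

Put $\rho(X,\beta)=k^3$ and $M=k^2m$. For $j\le N$ and $i\le k$, let $\gamma_{ji}$ be standard Gaussian and let $\pi_{ji}$ be uniformly distributed on $\{1,\dots,M\}$, all these variables being independent. Define
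$$J:\mathbb R^N\to L_2(\ell_2^M(X)),\qquad J':\mathbb R^N\to L_2(\ell_2^M(X^*))$$
by
$$(Ja)_\mu=\sum_{\pi_{ji}=\mu}a_j\gamma_{ji}x_i,\qquad(J'b)_\mu=\sum_{\pi_{ji}=\mu}b_j\gamma_{ji}x_i^*.$$
By (5.1), $\mathbb E\langle Ja,J'b\rangle=\langle a,b\rangle$.

For $a\in\mathbb R^N$ write $\sigma_{i\mu}(a)=(\sum_{j:\pi_{ji}=\mu}a_j^2)^{1/2}$, so that $\sum_\mu\sigma_{i\mu}(a)^2=\|a\|_2^2$. Conditioning on $\pi$, we have
$$\|Ja\|^2=\mathbb E\sum_\mu\ell\big(\sigma_{1\mu}(a)x_1,\dots,\sigma_{k\mu}(a)x_k\big)^2,$$
and similarly for $J'$. We need four estimates.

First, the bound on $t_k(X)$ gives
$$\|Ja\|\le C\beta\|a\|_2.\tag{5.3}$$

Second, the variables $\sigma_{i\mu}(a)$ with different $i$ are independent, and
$$\mathbb E\sigma_{i\mu}(a)\le(\mathbb E\sigma_{i\mu}(a)^{4/3})^{3/4}\le M^{-3/4}\|a\|_{4/3}.$$
Using the triangle inequality and expanding the square, we get
$$\|Ja\|^2\le\mathbb E\sum_\mu\Big(\sum_i\sigma_{i\mu}(a)\|x_i\|\Big)^2\le\|a\|_2^2+kM^{-1/2}\|a\|_{4/3}^2.\tag{5.4}$$
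Here $kM^{-1/2}=m^{-1/2}$. If $a=a'+a''$, apply (5.3) to $a'$ and (5.4) to $a''$. Since $\|a''\|_2\le\|a\|_2+\|a'\|_2$, this yields $\|Ja\|\le C|a|_{m,\beta}$.

Third, conditionally on $\pi$ the vectors $(J'b)_\mu$ are independent and symmetric. Their sum is distributed as $\|b\|_2\sum\gamma_ix_i^*$. By (5.1) and (5.2),
$$\|J'b\|\le C\|b\|_2.\tag{5.5}$$

Fourth, $\sigma_{i\mu}(b)^2$ has mean $\|b\|_2^2/M$ and variance at most $\|b\|_4^4/M$. Thus
$$\mathbb E\max_i\sigma_{i\mu}(b)^2\le\|b\|_2^2/M+(k/M)^{1/2}\|b\|_4^2.$$
The contraction principle and (5.1) now give
$$\|J'b\|^2\le C\beta^{-2}\big(\|b\|_2^2+(kM)^{1/2}\|b\|_4^2\big).\tag{5.6}$$

Every $b$ in the dual unit ball of $|\cdot|_{m',\beta}$ can be written as $b'+b''$, where
$$\|b'\|_2\le1,\qquad\|b''\|_2\le\beta,\qquad\|b''\|_4\le(m')^{-1/4}.$$
Since $kM\le m'$, estimates (5.5) and (5.6) give $\|J'b\|\le C$. Hence the formula $\langle Qw,b\rangle=\mathbb E\langle w,J'b\rangle$ defines an operator
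$$Q:L_2(\ell_2^M(X))\to(\mathbb R^N,|\cdot|_{m',\beta})$$
with $\|Q\|\le C$ and $QJ=I$.

Finally, replace $J$ by its conditional expectation on a sufficiently fine finite $\sigma$-algebra. Then $QJ$ is as close to the identity as we wish, and composing $Q$ with $(QJ)^{-1}$ completes the proof. ∎

**Theorem 5.2.** *Let $X$ be a K-convex Banach space which is not isomorphic to a Hilbert space. Then $\ell_2(X)$ has a continuum of mutually non-isomorphic complemented subspaces, none of which has an unconditional basis.*

*Proof.* Suppose first that $X$ is not of type 2. Choose an increasing sequence of integers $\rho_n\ge2$ such that
$$\rho_n\ge\rho(X,2^\kappa),\qquad\rho_n\ge\rho(\ell_{4/3},2^\kappa)\qquad(0\le\kappa\le n).$$
Given a sequence $(\varepsilon_j)$ as in (4.1), let $E_n$ be the space of Section 4 with parameters $n$ and $\rho_n$. Put $Y=(\sum_{n\ge1}E_n)_2$.

We claim that $Y$ is isomorphic to a complemented subspace of $\ell_2(X)$. By Lemma 4.2 and (4.1), there is an absolute integer $j$ such that $\|P(I-S)\Pi_jP\|\le\frac12$ for every $n$. On the corresponding space $W$ consider
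$$D=(I-\Pi_j)+S\Pi_j.$$
The summands of $W$ with $\kappa<j$ are $2^j$-isomorphic to Hilbert spaces, and $\ell_2$ is 1-complemented in $\ell_2(X)$. On each remaining summand, $S$ is an $\ell_2$-sum of identity maps from $|\cdot|_{m_l,2^\kappa}$ to $|\cdot|_{m_{l+1},2^\kappa}$ and one zero map. By Lemma 5.1, $D$ therefore $C$-factors through a finite $\ell_2$-sum of copies of $X$, with $C$ independent of $n$.

For $y\in E_n$ we have
$$y-PDy=P(I-S)\Pi_jPy.$$
Thus $PD$ is invertible on $E_n$, with inverse of norm at most 2. It follows that the identities of the spaces $E_n$ factor uniformly through finite $\ell_2$-sums of $X$. Taking the $\ell_2$-sum of these factorizations proves the claim. The same argument shows that $Y$ is isomorphic to a complemented subspace of $\ell_2(\ell_{4/3})$.

Now choose integers $k_0=1,k_1,k_2,\dots$ with
$$k_{i+1}\ge32k_i,\qquad k_{i+1}\ge16^i\rho_i^{\,2k_i^2}.$$
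For real $a\ge1$, let $Y_a$ be the space obtained from $\varepsilon_j=k_{\lfloor aj\rfloor}^{-2}$. This sequence satisfies (4.1).

Proposition 4.3(1), with $j=\lceil i/a\rceil$, gives an upper bound for $t_{k_i}(Y_a)$. For $n=\lfloor(i-1)/a\rfloor\ge1$, the integer $N$ used to define $E_n$ is at most $k_i$, so Proposition 4.3(2) gives a lower bound. Together they show that, for large $i$,
$$c\,2^{i/a}\le t_{k_i}(Y_a)\le C\,2^{i/a}.$$

Thus the spaces $Y_a$ are mutually non-isomorphic, and none is Hilbertian. Since $k_i\ge32^i$, we also have $k_i^{-1/4}t_{k_i}(Y_a)\to0$. By Theorem 3.2, no $Y_a$ has an unconditional basis.

It remains to consider the case when $X$ has type 2. By (D), $X$ does not have cotype 2, so $X^*$ is K-convex and not of type 2. Apply the preceding construction to $X^*$. By duality and the principle of local reflexivity, the identities of the spaces $E_n^*$ factor uniformly through finite $\ell_2$-sums of $X$. Hence $Y_a^*$ is isomorphic to a complemented subspace of $\ell_2(X)$. Since the spaces $Y_a$ are reflexive, their duals are also mutually non-isomorphic and have no unconditional bases. ∎

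**Corollary 5.3.** *For a separable K-convex space $X$, the following are equivalent.*

1. *$X$ is isomorphic to a Hilbert space.*
2. *Every complemented subspace of $\ell_2(X)$ has an unconditional basis.*
3. *$\ell_2(X)$ has fewer than continuum many complemented subspaces, up to isomorphism.*

**Remarks.** The factorizations use only finite-dimensional spaces. For $1<q<\infty$ with $q\ne2$, the examples therefore already occur in $(\sum\ell_q^n)_2$.

The construction depends on $X$ only through a lower bound for $\rho_n$. Consequently, if $X_1$ and $X_2$ are any two K-convex spaces not of type 2, then $\ell_2(X_1)$ and $\ell_2(X_2)$ have a common complemented subspace without an unconditional basis.

## 6. Further examples: sums of c₀, ℓ₁ and ℓ₂

We write $Z_{p,q}=\ell_p(\ell_q)$ and $B_{p,q}=(\sum_n\ell_q^n)_p$. Each of these is isomorphic to its own $\ell_p$-sum. By Pełczyński's decomposition method [17], a complemented subspace of either space which contains a complemented copy of that space is isomorphic to it.

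We use Sudakov's inequality ([11], Theorem 3.18) in the following form. If $T\subset\mathbb R^k$ is bounded and $w=\mathbb E\sup_{v\in T}|\sum\gamma_iv_i|$, then $T$ can be partitioned into at most $N(\epsilon)$ sets of Euclidean diameter at most $\epsilon w$. The number $N(\epsilon)$ depends only on $\epsilon$.

**Lemma 6.1.** *Every K-convex complemented subspace $Y$ of $\ell_2(\ell_1)$ is isomorphic to a Hilbert space.*

*Proof.* By (D), it suffices to prove that $Y$ has type 2. Let $y_1,\dots,y_k\in Y$ satisfy $\sum\|y_i\|^2=1$, and put $\lambda=\ell(y_1,\dots,y_k)$. Apply (B) in $Y$ and compose with the projection. This gives bounded functionals $y_i^*$ on $\ell_2(\ell_1)$ such that
$$\sum\langle y_i,y_i^*\rangle=\lambda,\qquad\ell(y_1^*,\dots,y_k^*)\le C.$$
Set
$$u_{st}=(y_i(s,t))_{i\le k},\qquad v_{st}=(y_i^*(s,t))_{i\le k},\qquad w_s=\mathbb E\sup_t\Big|\sum_i\gamma_iy_i^*(s,t)\Big|.$$
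Then $\sum_sw_s^2\le C^2$ and $\|v_{st}\|_2\le2w_s$.

For each $s$, partition the indices $t$ into at most $N(\epsilon)$ sets, on each of which $v_{st}$ varies by at most $\epsilon w_s$. For each such set $D$,
$$\Big\|\sum_{t\in D}u_{st}\Big\|_2\le\Big(\sum_i\|y_i(s,\cdot)\|_1^2\Big)^{1/2}.$$
Replacing $v_{st}$ by one of its values on each set, we obtain
$$\begin{aligned}\lambda=\sum_{s,t}\langle u_{st},v_{st}\rangle&\le\epsilon\sum_sw_s\sum_t\|u_{st}\|_2+2N(\epsilon)\sum_sw_s\Big(\sum_i\|y_i(s,\cdot)\|_1^2\Big)^{1/2}\\&\le C\epsilon\Big\|\Big(\sum y_i^2\Big)^{1/2}\Big\|+2CN(\epsilon)\\&\le2C\epsilon\lambda+2CN(\epsilon).\end{aligned}$$
Taking $\epsilon=1/(4C)$ bounds $\lambda$ independently of the vectors. ∎

**Proposition 6.2.** *Let $q=1$ or $q=\infty$. Every infinite-dimensional complemented subspace of $B_{2,q}$ is isomorphic to $\ell_2$ or to $B_{2,q}$.*

*Proof.* By reflexivity and duality, we may assume that $q=1$. Let $Y$ be complemented in $B=B_{2,1}$. By Lemma 6.1, we may assume that $Y$ is not K-convex.

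For every $n$, any finite-codimensional subspace of $Y$ then contains unit vectors $y_1,\dots,y_n$ which are 2-equivalent to the basis of $\ell_1^n$. In a 2-concave lattice, Rademacher averages are equivalent to square functions ([13], Theorem 1.d.6). Thus $\|(\sum y_i^2)^{1/2}\|\ge cn$. Since $\sum y_i^2\le(\max|y_i|)\sum|y_i|$, it follows that
$$\big\|\max_i|y_i|\big\|\ge c^2n.$$

Split a positive norming functional for $\max|y_i|$ according to the index at which the maximum is attained, and insert the signs of the $y_i$. We obtain disjoint functionals $y_i^*$ with
$$\Big\|\sum|y_i^*|\Big\|\le1,\qquad\sum\langle y_i,y_i^*\rangle\ge c^2n.$$
Each column of the matrix $(\langle y_i,y_j^*\rangle)_{j,i}$ has absolute sum at most one. At least $c^2n/2$ of its diagonal entries are at least $c^2/2$.

Choose $k$ of these indices at random. The expected absolute sum of the off-diagonal entries of the resulting submatrix is $O(k^2/n)$. For large $n$, some such submatrix is therefore invertible on $\ell_1^k$, with inverse of norm at most $4/c^2$. This gives uniformly bounded operators
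$$A_k:\ell_1^k\to Y,\qquad D_k:B\to\ell_1^k,\qquad D_kA_k=I,$$
where the range of $A_k$ lies in any prescribed finite-codimensional subspace of $Y$.

Given $\eta>0$, we can thus choose these operators inductively, together with projections $F_k$ onto successive finite intervals of summands of $B$, so that $\|A_k-F_kA_k\|\le\eta2^{-k}$. Define
$$A(x_k)=\sum A_kx_k,\qquad Dx=(D_kF_kx)_k.$$
Then $A:B\to Y$ and $D:B\to B$ are bounded, and $\|DA-I\|\le C\eta$. Hence $Y$ contains a complemented copy of $B$, and so $Y\cong B$. ∎

The next reduction is analogous to the one used by Odell [16] for $q=2$.

**Lemma 6.3.** *Let $1\le p,q\le\infty$ with $p\ne q$, and let $Y$ be complemented in $Z=Z_{p,q}$. Then either $Y\cong Z$, or $Y$ is isomorphic to a complemented subspace of $\ell_q\oplus B_{p,q}$.*

*Proof.* Let $P$ be a projection onto $Y$. Let $H_n$ be the projection of $Z$ onto its first $n$ summands, and put $G_n=I-H_n$. Let $Q_m$ retain the first $m$ coordinates in every summand. Write $\|\cdot\|_e$ for the distance to the compact operators, and define
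$$\omega(T)=\sup_n\|H_nTH_n\|_e.$$

By Pitt's theorem ([12], Proposition 2.c.3), for every operator $T$ on $Z$ and every fixed $n$,
$$\lim_N\|H_nTG_N\|=0\ \text{ if }q<p,\qquad\lim_N\|G_NTH_n\|=0\ \text{ if }q>p.\tag{6.1}$$
Indeed, otherwise blocks on successive summands would produce a non-compact operator from $\ell_{\max(p,q)}$ to $\ell_{\min(p,q)}$. In both cases $H_nTT'H_n=\lim_NH_nTH_NT'H_n$ in norm, and so
$$\omega(TT')\le\omega(T)\omega(T').$$

If $\omega(T)=0$, then $T$ is a norm limit of operators factoring through $B_{p,q}$. To see this when $q<p$, note that by (6.1) each row of $T$ is a compact operator $Z\to\ell_q$. Truncate its range to finitely many coordinates, with summable errors. When $q>p$, the columns are compact and we truncate their domains instead, which is possible because $q>1$.

Put $T_n=G_nPG_n$. The sequence $\omega(T_n)$ is decreasing, and there are two cases.

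*Case 1: $\omega(T_n)\to0$.* If $q<p$ and $n>n_0$, then (6.1) gives
$$\|H_nPG_n\|_e\le\|H_{n_0}PG_n\|+\omega(T_{n_0}).$$
Hence $\|H_nPG_n\|_e\to0$. If $q>p$, the same argument gives $\|G_nPH_n\|_e\to0$. Since
$$T_n-T_n^2=G_nPH_nPG_n,$$
in either case $\|T_n-T_n^2\|_e\to0$.

In a Banach algebra, a bounded sequence of asymptotically idempotent elements is asymptotic to a sequence of idempotents. Applying this in the Calkin algebra, we find $T_n'$ such that $\|T_n'-T_n\|\to0$ and $(T_n')^2-T_n'$ is compact. For large $n$ we have $\omega(T_n')<1$ and $\omega(T_n')\le\omega(T_n')^2$. Thus $\omega(T_n')=0$.

As $P=H_nP+G_nPH_n+T_n$, the projection $P$ is a norm limit of operators $T$ factoring through $\ell_q\oplus B_{p,q}$. If $T$ is close enough to $P$, then $PT$ is invertible on $Y$. This gives the second alternative.

*Case 2: $\omega(T_n)>\epsilon>0$ for all $n$.* There are projections $F_j$ onto successive finite intervals of summands with $\|F_jPF_j\|_e>\epsilon$.

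For every closed finite-codimensional subspace $X_0$ of $F_jZ$ and every $m$, there is a finitely supported $z$ in the unit ball of $X_0$ with
$$\|(I-Q_m)F_jPz\|>\epsilon/4.$$
Indeed, up to an arbitrarily small error, the unit ball of $F_jZ$ is covered by finitely many translates of twice the unit ball of $X_0$. If no such $z$ existed, we would have $\|(I-Q_{m'})F_jPF_j\|<\epsilon$ for large $m'$, a contradiction.

Let $j(r)$ take every value infinitely often. We can now choose inductively finitely supported vectors $z_r$ and functionals $z_r^*$, of norm at most one and carried by $F_{j(r)}$. We take their inner coordinates beyond those used at all earlier steps, and arrange that
$$\langle Pz_r,z_r^*\rangle>\epsilon/4,\qquad\langle Pz_r,z_{r'}^*\rangle=0,\qquad|\langle Pz_{r'},z_r^*\rangle|<4^{-r}\epsilon/8\qquad(r'<r).$$

For each $j$, pass to a subsequence of the steps with $j(r)=j$. By compactness, we may assume that the scalar vectors $(\|z_r(s,\cdot)\|)_s$ and $(\|z_r^*(s,\cdot)\|)_s$ are dominated by fixed vectors of norm at most 2, in $\ell_p$ and its dual respectively. Relabel the retained pairs as $(z_{j,m},z_{j,m}^*)$.

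Disjointness of the inner supports shows that
$$Ae_{j,m}=z_{j,m},\qquad Dx=(\langle x,z_{j,m}^*\rangle)_{j,m}$$
define operators on $Z$ of norm at most 2. The diagonal entries of $DPA$ exceed $\epsilon/4$, and its other entries have absolute sum less than $\epsilon/8$. Hence $DPA$ is invertible. So $Y$ contains a complemented copy of $Z$, and $Y\cong Z$. ∎

**Theorem 6.4.** *Let $p,q\in\{1,2,\infty\}$ be distinct. Every infinite-dimensional complemented subspace of $\ell_p(\ell_q)$ is isomorphic to one of*
$$\ell_p,\qquad\ell_q,\qquad\ell_p\oplus\ell_q,\qquad B_{p,q},\qquad\ell_q\oplus B_{p,q},\qquad\ell_p(\ell_q).$$
*In particular, it has an unconditional basis.*

*Proof.* By Lemma 6.3, we need only consider a complemented subspace $Y$ of $\ell_q\oplus B_{p,q}$. Every infinite-dimensional subspace of $B_{p,q}$ contains $\ell_p$, so every operator from $\ell_q$ to $B_{p,q}$ is strictly singular. The theorem of Edelstein and Wojtaszczyk ([7]; [12], Theorem 2.c.13) then gives $Y\cong Y_1\oplus Y_2$, with $Y_1$ complemented in $\ell_q$ and $Y_2$ complemented in $B_{p,q}$.

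If $Y_1$ is infinite-dimensional, it is isomorphic to $\ell_q$ [17]. If $Y_2$ is infinite-dimensional, it is isomorphic to $\ell_p$ or to $B_{p,q}$. This is Proposition 6.2 when $p=2$, and it is proved in [4] when $p\in\{1,\infty\}$. Finite-dimensional summands are absorbed by each space on the list. ∎

**Corollary 6.5.** *For $1\le q\le\infty$, the following are equivalent.*

1. *$\ell_2(\ell_q)$ has only finitely many infinite-dimensional complemented subspaces, up to isomorphism.*
2. *Every complemented subspace of $\ell_2(\ell_q)$ has an unconditional basis.*
3. *$q\in\{1,2,\infty\}$; that is, $\ell_q$ has a unique unconditional basis.*

*Proof.* Combine Theorems 5.2 and 6.4. ∎

**Remarks.** The essential new case of Theorem 6.4 is $p=2$; the other cases rest on [4]. Together with the uniqueness theorems of [4], they show that every complemented subspace of $\ell_1(\ell_2)$, $c_0(\ell_2)$, $\ell_1(c_0)$ or $c_0(\ell_1)$ has a unique unconditional basis, up to permutation.

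Our construction uses the outer $\ell_2$-sum in an essential way. We do not know whether $\ell_p(\ell_q)$ has a complemented subspace without an unconditional basis when $1<p,q<\infty$ and $p,q,2$ are distinct. By Lemma 6.3 and the splitting argument above, this is a question about $B_{p,q}$.
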